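\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem,a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ent}{\mathcal{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\ba}{\mathbf{a}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{assump}{Assumptions}
\numberwithin{equation}{section}

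\title{The Calabrese--Cardy law: variance and entropy asymptotics\\ for anharmonic quantum chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a chain of $n$-component quantum oscillators with a finite-range, uniformly convex interaction with bounded second and third derivatives. We prove that in the ground state a block of $L$ sites has entanglement entropy $\frac n3\log L+\O((\log\log L)^2)$. This is the prediction of conformal field theory with central charge $n$. No integrability and no small parameter are assumed. We also prove a central limit theorem for the entanglement spectrum, and a parameter-free relation between the entropy of the block and the fluctuations of its length and momentum. The latter replaces the relation between entropy and number variance which holds for free fermions.
\end{abstract}

\tableofcontents

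\section{Introduction}

This article concerns the \emph{entanglement entropy} and the \emph{fluctuations} of one-dimensional critical systems which are neither free nor exactly solvable. Fix integers $n\ge1$ and $\ell\ge0$. To each site $x$ of the ring $\Z_N=\Z/N\Z$ attach a displacement $q_x\in\R^n$, a momentum $p_x=-i\partial/\partial q_x$ and a strain $r_x=q_x-q_{x-1}$. The anharmonic chain is the Schr\"odinger operator
\begin{equation}\label{H}
H:=\frac12\sum_{x\in\Z_N}|p_x|^2+U(q),\qquad U(q):=\sum_{x\in\Z_N}V(r_x,\dots,r_{x+\ell}).
\end{equation}

\begin{assump}\label{ass}
The function $V:(\R^n)^{\ell+1}\to\R$ is smooth, and its derivatives of orders two and three are bounded. There is $\lambda\in(0,1]$ such that, for every $N>\ell$, the Hessian $a$ of $r\mapsto\sum_xV(r_x,\dots,r_{x+\ell})$ satisfies $\lambda\le a\le\lambda^{-1}$ on all of $(\R^n)^{\Z_N}$.
\end{assump}

For nearest neighbours ($\ell=0$) the last condition reads $\lambda\le V''\le\lambda^{-1}$. An example with $n=1$ is $V(r)=r^2/2+g\log\cosh r$, for any $g>0$. We assume no symmetry of $V$, and $\lambda$ may be arbitrarily small.

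We remove the free motion of the centre of mass by letting $H$ act on functions which are invariant under adding a constant to $q$. Such a function is determined by its restriction to $\{q_0=0\}$. With
\[
A:=\{1,\dots,L\},\qquad B:=\{L+1,\dots,N-1\},
\]
the Hilbert space is thus $L^2((\R^n)^A)\otimes L^2((\R^n)^B)$. The operators on the first factor are generated by the strains and momenta $(r_x,p_x)_{x\in A}$. The operator $H$ has a unique positive normalized ground state $\Psi$. The reduced state of the block $A$ and its entanglement entropy are
\[
\rho_L:=\tr_B|\Psi\rangle\langle\Psi|,\qquad \Ent_L:=-\tr(\rho_L\log\rho_L).
\]

In a gapped spin chain the entropy of a block stays bounded \cite{Ha}. For a critical chain, conformal field theory (CFT) predicts \cite{HLW,VLRK,Ko,CC}
\begin{equation}\label{cft}
\Ent_L\sim\frac{\mathrm c}{3}\log L,
\end{equation}
where $\mathrm c$ is the central charge. The main content of \eqref{cft} is \emph{universality}: the coefficient should not depend on the microscopic interaction. The low-energy excitations of \eqref{H} are expected to be $n$ branches of sound waves, so that $\mathrm c=n$.

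For free fermions, \eqref{cft} comes with the relation
\begin{equation}\label{free}
\Ent\sim\frac{\pi^2}{3}\var\mathbf X
\end{equation}
between the entropy of a region and the number $\mathbf X$ of particles in it. Motivated by \eqref{cft} and \eqref{free}, Deleporte and Lambert \cite{DL} computed the number variance of trapped free fermions in any dimension, and determined the entropy up to an iterated logarithmic factor. The entropy asymptotics that they conjectured were proved by Ma and Zheng \cite{MZ}. These results show that the law is insensitive to the external potential. Their proofs use the reduction of a free system to a one-body operator, which is lost as soon as the particles interact. Here we prove universality with respect to the interaction, for all chains satisfying Assumptions~\ref{ass}.

\subsection{Statement of results}

All constants below depend only on $V$. In particular, the results are uniform in the size $N$ of the ring. Our main result is \eqref{cft}.

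\begin{theorem}\label{thm:ent}
Under Assumptions~\ref{ass}, there are constants $C,L_0$ such that, whenever $L_0\le L\le N/2$,
\[
-C\log\log L\ \le\ \Ent_L-\frac n3\log L\ \le\ C(\log\log L)^2 .
\]
\end{theorem}

Keeping the centre of mass, in a fixed Gaussian wave packet, would change the entropy by $\O(\log\log N)$ only; see Remark~\ref{rem:cm}.

The proof also describes the \emph{entanglement spectrum}. Let $\varrho_1\ge\varrho_2\ge\cdots$ be the eigenvalues of $\rho_L$, and let $J$ be a random index with $\PP(J=j)=\varrho_j$. Then $\Ent_L=\E[-\log\varrho_J]$.

\begin{theorem}\label{thm:clt}
Under Assumptions~\ref{ass}, as $L\to\infty$ with $N\ge2L$, both
\[
\frac{-\log\varrho_J-\frac n3\log L}{\sqrt{\frac n3\log L}}\qquad\text{and}\qquad
\frac{\log J-\frac n3\log L}{\sqrt{\frac n3\log L}}
\]
converge in distribution to a standard Gaussian variable.
\end{theorem}

The equality of mean and variance is a further prediction of CFT \cite{CL,NF}. The second statement determines, to two orders in the exponent, the Schmidt rank needed to approximate $\Psi$ with any fixed fidelity in $(0,1)$.

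We now turn to fluctuations. Let $\mathbf Q_L:=\sum_{x\in A}r_x$ and $\mathbf P_L:=\sum_{x\in A}p_x$ be the elongation and the momentum of the block.

\begin{theorem}\label{thm:var}
Under Assumptions~\ref{ass}, for each $N$ there is a real symmetric $n\times n$ matrix $\vv$, with $\lambda^{1/2}\le\vv\le\lambda^{-1/2}$, such that for $2\le L\le N/2$
\[
\cov\mathbf Q_L=\frac{\vv^{-1}}{\pi}\log L+\O(1),\qquad \cov\mathbf P_L=\frac{\vv}{\pi}\log L+\O(1).
\]
\end{theorem}

The eigenvalues of $\vv$ are the speeds of sound, and they depend on $V$. So the ratio of the entropy to a single variance is no longer universal, as anticipated in \cite{SRL}. By Theorems~\ref{thm:ent} and~\ref{thm:var}, the universal counterpart of \eqref{free} is
\[
\Ent_L\sim\frac\pi3\,\tr\sqrt{\cov\mathbf Q_L\ \cov\mathbf P_L}\,.
\]

All three theorems use the following estimate. Let $(\nabla f)_x=f_x-f_{x-1}$ and $\Lambda:=(\nabla^*\nabla)^{1/2}$.

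\begin{theorem}\label{thm:vac}
Under Assumptions~\ref{ass}, there are constants $C$ and $\delta\in(0,\frac12]$ such that, with the same matrix $\vv$, for every $f:\Z_N\to\C^n$,
\[
\big\|\langle f,\,p-i\vv\Lambda q\rangle\Psi\big\|^2\le C\langle f,\Lambda^{1+2\delta}f\rangle .
\]
\end{theorem}

The operators $p-i\vv\Lambda q$ annihilate the ground state of the harmonic chain with speeds $\vv$. Thus, at long wavelengths, $\Psi$ is the phonon vacuum up to a polynomially small error.

\subsection{Organisational remarks}

Subsections~\ref{sec:grad} and~\ref{sec:cft} discuss earlier work and the questions left open.

The proofs are based on the Hessian $M$ of $-\log\Psi$, viewed as a random matrix under $\Psi^2$. Section~\ref{sec:gs} expresses $M$ through a stochastic elliptic problem. Section~\ref{sec:hess} shows that the entries of $M$ decay essentially like $|x-y|^{-2}$ and that their macroscopic averages concentrate. Theorems~\ref{thm:var} and~\ref{thm:vac} are deduced in Section~\ref{sec:hom}.

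Theorems~\ref{thm:ent} and~\ref{thm:clt} are proved in Section~\ref{sec:ent}. The main step is to split the $nL$ degrees of freedom of the block into $\O(\log^4L)$ slow ones and the remaining fast ones. The entropy of the slow variables is bounded sharply in terms of their second moments. The fast variables need not be close to Gaussian. We bound their contribution by a Fisher information, which is small because $M$ decays. The entropy inequalities that make this possible are in Appendix~\ref{sec:app}.

\subsection{Relation to gradient fields and homogenization}\label{sec:grad}

By the Feynman--Kac formula, $\Psi^2$ is the law of a time slice of a uniformly convex gradient field on $\Z_N\times\R$. On $\Z^d$, such fields have a Gaussian scaling limit by the work of Naddaf and Spencer \cite{NS}; see also \cite{GOS}, and \cite{CS,AW} for quantitative results. Theorems~\ref{thm:var} and~\ref{thm:vac} are the continuous-time counterparts that one expects from this theory.

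Several of our tools come from the same subject. Combining the estimate of Meyers \cite{Me} with a variance inequality is an idea of Naddaf and Spencer; see the account in \cite{GO}. Stationarity was used to prove averaged kernel bounds by Delmotte and Deuschel \cite{DD}. The proof of Lemma~\ref{lem:linear} is a version of the oscillating test function method \cite{MT}. In place of the usual Helffer--Sj\"ostrand representation we use a Riccati equation, as in linear-quadratic control \cite{Bi}. No maximum principle is needed, which is why $n$ and $\ell$ are arbitrary.

A Gaussian scaling limit cannot by itself imply Theorem~\ref{thm:ent}. For instance, placing an independent critical fermion chain on the same sites changes the coefficient in \eqref{cft}, but no correlation function of $q$ and $p$. The upper bound has to exclude any logarithmic entanglement other than that of the sound waves.

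\subsection{Conformal field theory \& entanglement entropy}\label{sec:cft}

Rigorous results on \eqref{cft} and its higher-dimensional analogue have centred on quasi-free states, through Toeplitz determinants and Widom-type trace formulae \cite{JK,KM,LSS,DL,MZ}; see \cite{ECP} for a review. The harmonic chain, which is \eqref{H} with a quadratic $V$, is studied in \cite{AEPW,BR}. Logarithmic entropies are also known for certain frustration-free chains with explicit ground states \cite{BCMNS}, which are not conformal. For interacting conformal systems there is much numerical evidence, for example \cite{VLRK,HRMD}. We know of no earlier proof of \eqref{cft} for a class of interacting Hamiltonians without an exact solution.

Our results have three limitations. They concern the von Neumann entropy, and not the R\'enyi entropies $\Ent_L^{(\alpha)}=(1-\alpha)^{-1}\log\tr\rho_L^\alpha$. They do not identify a constant term. Finally, the upper bound on $V''$ excludes the quartic Fermi--Pasta--Ulam--Tsingou potential. The following form of the prediction of \cite{CC} therefore remains open.

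\begin{conj}
Let $V$ satisfy Assumptions~\ref{ass}, or let $n=1$ and $V(r)=r^2/2+gr^4$ with $g>0$. For every $\alpha\ge1$, one has $\Ent_L^{(\alpha)}\sim\frac n6(1+\alpha^{-1})\log L$ as $L\to\infty$ with $N\ge2L$.
\end{conj}

\section{The ground state and its diffusion}\label{sec:gs}

\subsection{Notation}

\begin{enumerate}[leftmargin=*]
\item The letters $c,C$ denote positive constants which depend only on $V$, and $\asymp$ means equality up to such factors. For $x\in\Z_N$, $|x|$ is the distance to $0$ on the ring.
\item $\X:=(\R^n)^{\Z_N}$, complexified when needed, has the Euclidean norm $|\cdot|$. Its subspace $\X^\circ$ consists of the functions with sum zero, and $\X_I$ of those supported in $I$. An operator $M$ on $\X$ has $n\times n$ blocks $M_{xy}$, with Frobenius norms $|M_{xy}|$. Scalar functions on $\Z_N$ and $n\times n$ matrices act on $\X$ by multiplication.
\item Frequencies range over $k\in\frac{2\pi}N\Z\cap(-\pi,\pi]$, and $e_k(x):=N^{-1/2}e^{ikx}$. The symbol of $\Lambda$ is $\Lambda(k)=2|\sin(k/2)|$. We put $\|f\|_s:=|\Lambda^sf|$, where $f\in\X^\circ$ if $s<0$. The kernel of $\Lambda$ is the periodization of $4/(\pi(1-4x^2))$, so
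\begin{equation}\label{sob}
\|f\|_{1/2}^2\asymp\sum_{x\ne y}\frac{|f_x-f_y|^2}{|x-y|^2}.
\end{equation}
\item The gradient and the Laplacian in $q$ are $\partial$ and $\Delta$. We write $\Psi=e^{-u}$ and $M:=u''$. The function $u$ is smooth on $\X$, and invariant under adding constants and under rotations of the ring. The probability measure proportional to $\Psi^2\dd q$ is $\mu$. We realize it on $\X^\circ$ until Section~\ref{sec:ent}, and on $\{q_0=0\}$ there. This does not affect the law of functions of $\nabla q$.
\item We have $U''=\nabla^*a\nabla$, where $a=a(q)$ is symmetric and $a_{xy}=0$ for $|x-y|>\ell$. In operator norm,
\begin{equation}\label{lip}
\|a(q)-a(q')\|\le C\min\{1,|\nabla(q-q')|\}.
\end{equation}
\end{enumerate}

We repeatedly use the Brascamp--Lieb inequality \cite{BL}: under a probability density $e^{-W}$ with $W''\ge\mathsf A$, where $\mathsf A$ is a constant positive definite matrix, locally Lipschitz functions $F$ satisfy
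\begin{equation}\label{BL}
\var F\le\E\langle\partial F,\mathsf A^{-1}\partial F\rangle .
\end{equation}

\subsection{The Riccati equation}

The following comparison with the harmonic chain is essentially contained in \cite{BL}.

\begin{lem}\label{lem:convex}
For every $q$, one has $\lambda^{1/2}\Lambda\le M(q)\le\lambda^{-1/2}\Lambda$.
\end{lem}

\begin{proof}
We work on $\X^\circ$. Suppose that $0<\mathsf A\le W''\le\mathsf B$, and write $e^{t\Delta/2}e^{-W}=e^{-W_t}$. Then $W_t''(q)=t^{-1}-t^{-2}\Sigma$, where $\Sigma$ is the covariance of the density proportional to $y\mapsto e^{-W(y)-|y-q|^2/2t}$. By the Cram\'er--Rao inequality and \eqref{BL}, $(\mathsf B+t^{-1})^{-1}\le\Sigma\le(\mathsf A+t^{-1})^{-1}$. Hence
\[
\mathsf A(1+t\mathsf A)^{-1}\le W_t''\le\mathsf B(1+t\mathsf B)^{-1}.
\]
Put $\mathsf A_\pm=\lambda^{\mp1/2}\Lambda$, so that $\mathsf A_-^2\le U''\le\mathsf A_+^2$. It follows that $e^{-tU}e^{t\Delta/2}$ preserves the class of functions $e^{-W}$ with $\mathsf A_-\le W''\le\mathsf A_++t\mathsf A_+^2$. Start from $e^{-\langle q,\Lambda q\rangle/2}$, apply Trotter's formula, and let the total time tend to infinity. The convexity bounds pass to non-zero limits in $L^2$, and so they hold for the ground state.
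\end{proof}

The eigenvalue equation says that $\frac12\Delta u-\frac12|\partial u|^2+U$ is constant. Differentiating twice gives
\begin{equation}\label{ric}
\big(\tfrac12\Delta-\partial u\cdot\partial\big)M=M^2-U''.
\end{equation}
Let $\mathcal B$ be a Brownian motion on $\X^\circ$, with filtration $(\mathcal F_t)$, and consider
\[
\dd q(t)=-\partial u(q(t))\,\dd t+\dd\mathcal B(t).
\]
The drift is Lipschitz by Lemma~\ref{lem:convex}, and the process is reversible with respect to $\mu$. We write $\E_q$ when it starts from $q$, and $\E$ when it is stationary. The derivative of $q(t)$ with respect to $q(0)$ is given by
\[
\dot\Gamma(t)=-M(q(t))\Gamma(t),\qquad\Gamma(0)=\mathrm{Id}_\X .
\]
The matrix $\Gamma(t)$ fixes the constants, and it contracts $\X^\circ$ exponentially, at a deterministic rate depending on $N$. This justifies all the exchanges of integrals and derivatives below.

Put $D:=(\partial_t,\nabla)$ and $\ba(t):=\mathrm{diag}(\mathrm{Id},a(q(t)))$. A \emph{test process} is an adapted, absolutely continuous process $\gamma:\R_+\to\X$ with $\E_q\int|D\gamma|^2<\infty$. Its initial value may depend on $q$. Time integrals without limits are over $\R_+$.

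\begin{lem}\label{lem:weak}
Let $f\in\X$ and $w:=\Gamma f$. Then $\dot w(t)-\int_0^tU''w\,\dd s$ is a martingale, and for every test process $\gamma$,
\begin{equation}\label{weak}
\E_q\int\langle D\gamma,\ba Dw\rangle\,\dd t=\langle\gamma(0),M(q)f\rangle .
\end{equation}
Moreover,
\begin{equation}\label{apriori}
\E_q\int|Dw|^2\dd t\le C\|f\|_{1/2}^2,\qquad \E|Mf|^2\le C|\nabla f|^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $\dot w=-Mw$, It\^o's formula and \eqref{ric} show that the process in question is a local martingale. It is bounded, so it is a martingale, and $\dot w(t)=-\E_q[\int_t^\infty U''w\,\dd s\,|\,\mathcal F_t]$. As $\dot\gamma$ is adapted, Fubini's theorem gives
\[
\E_q\int\langle\dot\gamma,\dot w\rangle=-\E_q\int\langle\gamma-\gamma(0),U''w\rangle=-\E_q\int\langle\nabla\gamma,a\nabla w\rangle+\langle\gamma(0),M(q)f\rangle .
\]
This is \eqref{weak}. The choice $\gamma=w$ gives the first bound in \eqref{apriori}. In the same way, $M(q(t))-\int_0^t(M^2-U'')$ is a martingale. By stationarity $\E M^2=\E U''$, which gives the second bound.
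\end{proof}

\section{Estimates for the Hessian}\label{sec:hess}

\subsection{Off-diagonal decay}

For the harmonic chain with unit speeds, $M=\Lambda$. The next estimate is therefore sharp up to the logarithm.

\begin{prop}\label{prop:decay}
For every $d\ge1$,
\[
\sum_{|y|\ge d}\E|M_{y0}|^2\le Cd^{-3}\log(2d).
\]
\end{prop}

\begin{proof}
We may assume that $d$ is large and that $d\le N/2$. Let $\iota:\R^n\to\X$ be the inclusion at the site $0$, and $w:=\Gamma\iota$. This process has $n$ columns, and we sum scalar products over the columns.

\emph{Decay in time.} The matrix $\Gamma(t)$ is a limit of products $\prod_{j=1}^me^{-tM_j/m}$ with $M_j\ge\lambda^{1/2}\Lambda$. By H\"older's inequality for Schatten norms, the squared Hilbert--Schmidt norm of such a product is at most $\prod_j(\tr e^{-2tM_j})^{1/m}\le\tr e^{-2t\lambda^{1/2}\Lambda}$. Rotation invariance then gives
\begin{equation}\label{nash}
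\E|w(t)|^2=N^{-1}\E\|\Gamma(t)\|_{\rm HS}^2\le\frac{C}{1+t},\qquad 0\le t\le N.
\end{equation}

\emph{Energy away from the origin.} Let $\zeta_y(t):=\min\{1,(8|y|+t)/d\}$. We have
\[
\langle D(\zeta w),\ba D(\zeta w)\rangle=\langle D(\zeta^2w),\ba Dw\rangle+|\dot\zeta w|^2-\frac12\sum_{y,z}(\zeta_y-\zeta_z)^2\langle w_y,U''_{yz}w_z\rangle .
\]
Since $\zeta^2w$ vanishes at $t=0$, the first term on the right has expected integral zero by \eqref{weak}. The other two vanish for $t>d$ and are $\O(d^{-2}|w|^2)$. Hence, by \eqref{nash},
\begin{equation}\label{cacc}
\E\int\sum_{|y|\ge d/4}\big(|\dot w_y|^2+|(\nabla w)_y|^2\big)\dd t\le Cd^{-2}\log d .
\end{equation}

\emph{From the energy to the initial velocity.} Let $\varphi:\Z_N\to[0,1]$ be $C/d$-Lipschitz, equal to $0$ for $|y|\le d/2$ and to $1$ for $|y|\ge d$. We must bound $\Xi:=\E\langle M\iota,\varphi M\iota\rangle$. Let $w^s(t):=\Gamma(t)\Gamma(s)^{-1}\iota$ be the solution started at time $s$. By stationarity,
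\[
\E\int_s^\infty\big(\langle\dot w^s,\varphi\dot w^s\rangle+\langle\nabla w^s,\varphi a\nabla w^s\rangle\big)\dd t
\]
does not depend on $s$. We differentiate at $s=0$, where $\partial_sw^s$ equals $z:=\Gamma M(q(0))\iota$. Since $\varphi\nabla\iota=0$, this gives
\[
\Xi=\E\int\big(2\langle\varphi\dot z,\dot w\rangle+\langle(a\varphi+\varphi a)\nabla z,\nabla w\rangle\big)\dd t .
\]
On the other hand, \eqref{weak} with $\gamma=2\varphi z$ gives
\[
2\Xi=\E\int\big(2\langle\varphi\dot z,\dot w\rangle+2\langle a\nabla(\varphi z),\nabla w\rangle\big)\dd t .
\]
Subtracting, we find
\begin{equation}\label{rellich}
\Xi=\E\int\big\langle\big(2a[\nabla,\varphi]+[a,\varphi]\nabla\big)z,\nabla w\big\rangle\dd t .
\end{equation}
The matrix acting on $z$ has norm $\O(1/d)$, and its rows and columns vanish for $|y|<d/4$.

It remains to control $z$. Reversing the path on $[0,t]$ preserves its law and transposes $\Gamma(t)$. So $\Gamma(t)M(q(0))$ has the same law as $\Gamma(t)^{\mathsf T}M(q(t))=-\dot\Gamma(t)^{\mathsf T}$. With rotation invariance, this yields
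\[
\E|z_y(t)|^2=\E|\dot w_{-y}(t)|^2 .
\]
The claim now follows from \eqref{rellich}, \eqref{cacc} and the Cauchy--Schwarz inequality.
\end{proof}

Applying the Cauchy--Schwarz inequality on dyadic shells, we also obtain
\begin{equation}\label{l1}
\sum_{|y|\ge d}\big(\E|M_{y0}|^2\big)^{1/2}\le Cd^{-1}\sqrt{\log(2d)} .
\end{equation}

\subsection{Concentration}

\begin{prop}\label{prop:conc}
There is $\alpha\in(2,4]$, depending only on $\lambda$, such that for all $f,g\in\X$,
\[
\var\langle g,Mf\rangle\le C[f]^2[g]^2,\qquad\text{where }[f]:=|f|^{1/\alpha}|\nabla f|^{1-1/\alpha}.
\]
\end{prop}

For a bump of height one and width $m$, we have $\|f\|_{1/2}\asymp1$, whereas $[f]\asymp m^{1/\alpha-1/2}$ is small.

\begin{proof}
\emph{Higher integrability.} Fix the starting point $q$. In this proof, $L^\alpha$ refers to the product of the Wiener measure and $\dd t$, with the Euclidean norm on the values. For $y:\R_+\to\X$, let
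\[
\mathcal Ry:=D\int_0^te^{-(t-s)\Lambda}y(s)\,\dd s .
\]
This is the Fourier multiplier in time with symbol $m(\nu)=(i\nu,\nabla)(i\nu+\Lambda)^{-1}$. Each $m(\nu)$ is an isometry, and $|\nu|\,\|m'(\nu)\|\le2$. By Mikhlin's theorem for Hilbert spaces \cite[Section 6.1]{BeL}, $\mathcal R$ and $\mathcal R^*$ are bounded on $L^4$ by an absolute constant.

Let $\mathcal A$ be the map $y(t)\mapsto\E_q[y(t)|\mathcal F_t]$, which is a contraction on $L^2$ and on $L^4$. Then $\Pi:=\mathcal R\mathcal A\mathcal R^*$ is the orthogonal projection of $L^2$ onto
\[
\{D\gamma:\ \gamma\text{ is a test process and }\gamma(0)=0\}.
\]
By interpolation we can fix $\alpha\in(2,4]$ such that $(1-\lambda^2)\|\Pi\|_{L^\alpha\to L^\alpha}\le1-\lambda^2/2$.

Let $w=\Gamma f$ and $w^0=e^{-t\Lambda}f$. We have $\Pi D(w-w^0)=D(w-w^0)$, and $\Pi\ba Dw=0$ by \eqref{weak}. Therefore
\[
Dw=(1-\Pi)Dw^0+\Pi(1-\lambda\ba)Dw .
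\]
Here $\|1-\lambda\ba\|\le1-\lambda^2$, $Dw\in L^\alpha$, and $|Dw^0(t)|\le C\min\{|\nabla f|,|f|/t\}$. We conclude that
\begin{equation}\label{meyers}
\|Dw\|_{L^\alpha}\le C\|Dw^0\|_{L^\alpha}\le C[f].
\end{equation}

\emph{Dependence on the starting point.} Run the diffusion from $q$ and from $q'$ with the same Brownian motion, and mark the second set of objects by primes. Integrating the derivative of the flow along the segment $[q',q]$ and using \eqref{apriori}, we get $\|\nabla(q(\cdot)-q'(\cdot))\|_{L^2}\le C\|q-q'\|_{1/2}$. Put $s=\alpha/(\alpha-2)\ge2$. By \eqref{lip}, the operator norm of $a-a'$ is bounded in $L^s$ by $C\|q-q'\|_{1/2}^{2/s}$.

Each of $w=\Gamma f$ and $w'=\Gamma'g$ is a test process for the other. So \eqref{weak}, \eqref{meyers} and H\"older's inequality give
\[
\big|\langle g,(M(q)-M(q'))f\rangle\big|=\Big|\E_q\int\langle\nabla w',(a-a')\nabla w\rangle\Big|\le C[f][g]\,\|q-q'\|_{1/2}^{2/s}.
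\]
We may take $f,g$ real. Let $F=\langle g,Mf\rangle$ and $b=C[f][g]$, so that $|F(q)-F(q')|\le b+b\|q-q'\|_{1/2}$. The function $q\mapsto\inf_{q'}\{F(q')+b\|q-q'\|_{1/2}\}$ differs from $F$ by at most $b$, and it is $b$-Lipschitz for $\|\cdot\|_{1/2}$. Its variance is $\O(b^2)$ by \eqref{BL} and Lemma~\ref{lem:convex}.
\end{proof}

\section{Sound waves: Proof of Theorems~\ref{thm:var} and~\ref{thm:vac}}\label{sec:hom}

Let $\widetilde M:=M-\E M$. The operator $\E M$ commutes with rotations. Its symbol $\omega(k)$ is a Hermitian $n\times n$ matrix with $\omega(-k)=\overline{\omega(k)}$ and $\lambda^{1/2}\le\omega(k)/\Lambda(k)\le\lambda^{-1/2}$. In this section $k\neq0$, and $\xi,\xi'$ are unit vectors of $\C^n$. There are three steps.
\begin{itemize}[leftmargin=*]
\item \textbf{Step 1.} The fluctuation $\widetilde M$ is negligible on long waves.
\item \textbf{Step 2.} The locality of the interaction forces $\omega(k)$ to be asymptotically linear in $|k|$.
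\item \textbf{Step 3.} Inequality \eqref{BL} turns these facts into statements about $p$ and $q$.
\end{itemize}

\subsection{Step 1: Self-averaging}

\begin{lem}\label{lem:self}
There is $\delta\in(0,\frac12]$ such that $\E\|\widetilde Me_k\xi\|_{-1/2}^2\le C|k|^{1+2\delta}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:convex}, we may assume that $|k|$ is small. Write $\widetilde Me_k\xi=\sum_{k'\ne0}e_{k'}c_{k'}$ with random $c_{k'}\in\C^n$. These coefficients are orthogonal in $L^2(\mu)$ by rotation invariance, and $\sum\E|c_{k'}|^2\le Ck^2$ by \eqref{apriori}. For $1\le m\le N/2$, let $g_m(x):=(1-|x|/m)_+$. Orthogonality gives
\begin{equation}\label{theta}
\Theta(m):=\E\Big|\sum_xg_m(x)\big(\widetilde Me^{ik\cdot}\xi\big)_x\Big|^2\ge cm^2\sum_{|k'|\le1/m}\E|c_{k'}|^2 .
\end{equation}

We bound $\Theta$ in two ways. First, it is controlled by the second moments of the sums $\sum_y|(Mg_m\xi')_y|$. The sites $|y|\le2m$ contribute $\O(1)$, by the Cauchy--Schwarz inequality and \eqref{apriori}. The others are handled by \eqref{l1}. Thus $\Theta(m)\le C\log(2m)$.

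Second, let $d\ge\max\{2m,1/|k|\}$. Split the plane wave with a $1/d$-Lipschitz cutoff, equal to $1$ for $|x|\le d$ and to $0$ for $|x|\ge2d$. Apply Proposition~\ref{prop:conc} to the near part, using $[g_m\xi']\le C$, and \eqref{l1} to the far part. This gives
\[
\Theta(m)\le Cd\,|k|^{2-2/\alpha}+Cm^2d^{-2}\log d .
\]
Take $R:=|k|^{-(1-2/\alpha)/5}$ and $d:=2R^3/|k|$. We obtain $\Theta(m)\le CR^{-2}$ for $m\le R/|k|$.

Finally, the frequencies $|k'|>R|k|$ contribute $\O(|k|/R)$ to $\sum\E|c_{k'}|^2/|k'|$. For the others we use \eqref{theta} with $m=2^j/(R|k|)$, $j\ge0$; only the values $m\le N/2\pi$ are needed. Hence
\[
\sum_{k'\neq0}\frac{\E|c_{k'}|^2}{|k'|}\le\frac{C|k|}{R}+C\sum_m\frac{\Theta(m)}m\le C|k|\,\frac{\log R}{R}.\qedhere
\]
\end{proof}

\subsection{Step 2: The dispersion relation}

\begin{lem}\label{lem:linear}
There is a real symmetric matrix $\vv$ with $\lambda^{1/2}\le\vv\le\lambda^{-1/2}$ such that, for all $k$,
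\[
|\omega(k)-\Lambda(k)\vv|\le C|k|^{1+\delta}.
\]
\end{lem}

\begin{proof}
Let $w:=\Gamma e_k\xi$, $h:=e_ke^{-t\omega(k)}\xi$ and $z:=w-h$. Then $z(0)=0$ and $\dot z=-Mz-\widetilde Mh$. By Lemma~\ref{lem:convex}, $\partial_t|z|^2\le C\|\widetilde Mh\|_{-1/2}^2$. Stationarity, Lemma~\ref{lem:self} and \eqref{apriori} therefore give
\begin{equation}\label{sublin}
\sup_t\E|z(t)|^2\le C|k|^{2\delta},\qquad\E\int|Dw|^2\le C|k| .
\end{equation}

Let $|k|/2\le|k'|\le2|k|$, and define $w',h',z'$ in the same way from $(k',\xi')$. We shall compare the values of $\bar a(k):=\omega(k)^2/\Lambda(k)^2$ at $k$ and $k'$. Let $\varphi(x):=e^{i(k'-k)x}$ and $\chi(t):=\chi_0(|k|t)$, where $\chi_0\ge0$ is a fixed smooth function of integral one with compact support in $(0,c_0)$. The constant $c_0$ is so small that $e^{-t\omega(k)}$ and $e^{-t\omega(k')}$ are within $1/4$ of the identity, in operator norm, on the support of $\chi$. Write
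\[
\{F,G\}:=\E\int\chi\,\langle F,\varphi G\rangle\,\dd t .
\]

Test the equation \eqref{weak} for $w'$ with $\chi\varphi z$, and the one for $w$ with $\chi\overline\varphi z'$. The terms in which a derivative falls on $\chi$ or $\varphi$ are $\O(|k|^{1+\delta})$ by \eqref{sublin}. So both $\{\ba Dw',Dz\}$ and $\{Dz',\ba Dw\}$ are $\O(|k|^{1+\delta})$. Since $a$ has finite range, $\|[a,\varphi]\|\le C|k|$, whence $\{\ba Dw',Dw\}=\{Dw',\ba Dw\}+\O(k^2)$. Combining these facts,
\begin{equation}\label{divcurl}
\{\ba Dw',Dh\}=\{Dh',\ba Dw\}+\O(|k|^{1+\delta}).
\end{equation}

As $h'$ is deterministic, the right side involves only $\E[\ba Dw]$. By rotation invariance, $\E w$ and $\E[a\nabla w]$ are plane waves of frequency $k$. By Lemma~\ref{lem:weak}, $\partial_t^2\E w=\nabla^*\E[a\nabla w]$. Hence
\[
\E[\ba Dw]=\big(\partial_t,\ \Lambda(k)^{-2}\nabla\partial_t^2\big)\E w .
\]
Move the time derivatives onto $\chi Dh'$, where each costs a factor $\O(|k|)$. By \eqref{sublin} we may then replace $\E w$ by $h$, with an error $\O(|k|^{1+\delta})$. So the right side of \eqref{divcurl} equals $\{\dot h',\dot h\}+\{\nabla h',\bar a(k)\nabla h\}+\O(|k|^{1+\delta})$. The left side has the same expression with $\bar a(k')$. Since $|\langle\nabla e_{k'},\varphi\nabla e_k\rangle|\asymp k^2$ and $\xi,\xi'$ are arbitrary,
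\[
|k|\int\chi(t)\,e^{-t\omega(k')}\big(\bar a(k')-\bar a(k)\big)e^{-t\omega(k)}\dd t=\O(|k|^\delta).
\]
By the choice of $c_0$, the linear map applied here to $\bar a(k')-\bar a(k)$ is within $1/2$ of the identity. Thus $|\bar a(k')-\bar a(k)|\le C|k|^\delta$.

The case $k'=-k$ shows that $\bar a(k)$ is real up to $\O(|k|^\delta)$. For $k=2\pi m/N$ with $m\ge2$, we repeatedly replace $m$ by $\lceil m/2\rceil$ and sum a geometric series. Altogether,
\[
|\bar a(k)-\operatorname{Re}\bar a(2\pi/N)|\le C|k|^\delta
\]
for all $k\ne0$. Set $\vv:=(\operatorname{Re}\bar a(2\pi/N))^{1/2}$. The claim follows because the square root is Lipschitz on Hermitian matrices with spectrum in $[\lambda,\lambda^{-1}]$.
\end{proof}

\subsection{Step 3: Second moments}

\begin{proof}[Proof of Theorem~\ref{thm:vac}]
We have $(p-i\vv\Lambda q)\Psi=i(\partial u-\vv\Lambda q)\Psi$. The random vector $\partial u-\vv\Lambda q$ is centred, because its mean is rotation invariant and has sum zero. By \eqref{BL},
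\begin{equation}\label{vac}
\E\big|\langle f,\partial u-\vv\Lambda q\rangle\big|^2\le C\,\E\|(M-\vv\Lambda)f\|_{-1/2}^2\le C\langle f,\Lambda^{1+2\delta}f\rangle .
\end{equation}
For the last inequality, note that the middle quadratic form is rotation invariant. It is thus enough to take $f=e_k\xi$, and to apply Lemmas~\ref{lem:self} and~\ref{lem:linear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Let $X$ and $P$ be the covariance operators of $q$ and $p$ on $\X^\circ$. Integration by parts gives $P=\E[\partial u\otimes\partial u]=\frac12\E M$. Lemma~\ref{lem:linear} then estimates $P$, and \eqref{vac} with $f=e_k\xi$ transfers the estimate to $X$. For the symbols, we obtain
\begin{equation}\label{XP}
P(k)=\tfrac12\Lambda(k)\vv+\O(|k|^{1+\delta}),\qquad X(k)=\tfrac12\Lambda(k)^{-1}\vv^{-1}+\O(|k|^{\delta-1}).
\end{equation}
Now
\[
\cov\mathbf Q_L=\frac2N\sum_{k\ne0}(1-\cos kL)X(k),\qquad\cov\mathbf P_L=\frac2N\sum_{k\ne0}(1-\cos kL)\frac{P(k)}{\Lambda(k)^2}.
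\]
The errors in \eqref{XP} contribute $\O(1)$. The main terms are given by the elementary estimate
\begin{equation}\label{green}
\frac1N\sum_{k\ne0}\frac{1-\cos kL}{\Lambda(k)}=\frac1\pi\log L+\O(1),\qquad1\le L\le N/2.\qedhere
\end{equation}
\end{proof}

\section{Entropy estimates: Proof of Theorems~\ref{thm:ent} and~\ref{thm:clt}}\label{sec:ent}

From now on $q\in\X_A\oplus\X_B=\{q_0=0\}$, and $L\le N/2$ is large. We set
\[
Y:=(\log L)^{m_0},\qquad T:=2\log(L/Y),
\]
where $m_0$ is a constant, chosen large in terms of $\delta$.

\subsection{Preliminary computations}

For a function $f$ on the circle $\R/N\Z$ with orthonormal Fourier coefficients $\widehat f(k)$, let $\D(f):=\sum|k||\widehat f(k)|^2$. This is the Dirichlet integral of the harmonic extension of $f$ to the disc, so it is conformally invariant.

Map the disc onto the strip $\R\times(0,\pi)$, sending the points $\frac12$ and $L-\frac12$ to the two ends. Each of the two arcs between these points is then parametrized by
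\[
s(x)=\log\Big|\frac{\sin(\pi(x-\frac12)/N)}{\sin(\pi(x-L+\frac12)/N)}\Big|\in\R .
\]
If $\varsigma(x)$ is the distance from $x$ to the nearer of the two points, then
\begin{equation}\label{coord}
|s'(x)|\le C/\varsigma(x),\qquad cL/\varsigma(x)\le e^{|s(x)|}\le1+CL/\varsigma(x).
\end{equation}
Suppose that $f=\phi_1(s)$ on the arc $(\frac12,L-\frac12)$ and $f=\phi_2(s)$ on the other arc. Separation of variables in the strip gives, with the unitary Fourier transform on $\R$,
\begin{equation}\label{strip}
\D(f)=\int_\R\Big(\tau\coth(\pi\tau)\big(|\widehat\phi_1|^2+|\widehat\phi_2|^2\big)-\frac{2\tau}{\sinh\pi\tau}\operatorname{Re}\langle\widehat\phi_1,\widehat\phi_2\rangle\Big)\dd\tau .
\end{equation}

Let $\mathrm g(t):=(1+t)\log(1+t)-t\log t$, which is increasing and subadditive on $\R_+$. The geometric law $\mathrm{Geo}(\epsilon)$, with weights $(1-e^{-\epsilon})e^{-m\epsilon}$ for $m\ge0$, has entropy $\mathrm h(\epsilon):=\mathrm g(\frac12\coth\frac\epsilon2-\frac12)$. This function is decreasing, logarithmic at $0$ and exponentially small at infinity, and $\int_0^\infty\mathrm h=\pi^2/3$. Hence
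\begin{equation}\label{riemann}
\sum_{j\ge1}\mathrm h(2\pi^2j/t)\le\frac t6\quad(t>0),\qquad\sum_{1\le j\le T^2}\mathrm h(2\pi^2j/T)=\frac T6+\O(\log T).
\end{equation}

Finally, consider any decreasing probability weights $\varrho_j$, with entropy $\Ent$ and random index $J$. Then $\varrho_J\le1/J$. Gibbs' inequality, with reference weights proportional to $j^{-1-\theta}$, gives $\Ent\le(1+\theta)\E\log J+\log(1+1/\theta)$ for $\theta>0$; compare \cite{Wy}. Taking $\theta=1/\log L$,
\begin{equation}\label{wyner}
0\le\Ent-\E\log J\le C\log\log L\qquad\text{whenever }\Ent=\O(\log L).
\end{equation}

\subsection{The lower bound}

Consider the product of the laws $\mathrm{Geo}(2\pi^2j/T)$, $1\le j\le T^2$, each taken $n$ times. Arrange its weights in decreasing order, $\varrho^*_1\ge\varrho_2^*\ge\cdots$, and let $J_*$ be the associated random index.

\begin{prop}\label{prop:lower}
For every integer $m\ge1$, one has $\PP(J>m)\ge\PP(J_*>m)-T^{-2}$.
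\end{prop}

\begin{proof}
For a kernel $\psi$, let $d_m(\psi)$ be its $L^2$ distance to the kernels of rank at most $m$. This is a $1$-Lipschitz function of $\psi$, and $d_m(\Psi)^2=\PP(J>m)$.

\emph{A space of long waves.} Let $\mathcal E_j$ be the span of the first $j$ Dirichlet eigenfunctions of $[-T/2,T/2]$, extended by zero. Let $E=E_A\oplus E_B$ consist of the $\R^n$-valued functions $f$ on the circle for which the components of $\phi_1$ and $\phi_2$ lie in $\mathcal E_{\lfloor T^2\rfloor}$. By \eqref{coord}, such functions vanish for $\varsigma(x)\le cY$.

At least half of the $L^2$ mass of $\widehat\phi_i$ lies in $|\tau|\ge1/T$. The smaller eigenvalue of the form under the integral in \eqref{strip} is $\tau\tanh(\pi\tau/2)$. So $\D(f)\ge cT^{-2}\sum_i\|\phi_i\|_{L^2}^2$, and
\[
\|f'\|_{L^2}^2\le CY^{-1}\sum_i\|\phi_i'\|_{L^2}^2\le CT^4Y^{-1}\D(f).
\]
The restriction of $f$ to $\Z_N$ has Fourier coefficients $\sum_{l\in\Z}\widehat f(k+2\pi l)$. The terms with $l\neq0$ contribute $\O(\|f'\|_{L^2})$ in $\ell^2$, by the Cauchy--Schwarz inequality. With $\varepsilon:=T^2Y^{-1/2}$, we deduce
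\begin{equation}\label{sample}
\big|\,\|f\|_{1/2}-\D(f)^{1/2}\big|+|\nabla f|\le C\|f'\|_{L^2}\le C\varepsilon\,\D(f)^{1/2},\qquad f\in E.
\end{equation}
In particular, restriction identifies $E_A$ and $E_B$ with subspaces of $\X_A$ and $\X_B$.

\emph{A Gaussian state.} Let $\Phi$ be the normalized kernel on $E_A\times E_B$ proportional to $\exp(-\frac12\D(\vv^{1/2}f))$. A change of variables on each side removes $\vv$, so the $n$ components decouple. For one component, let $\sigma_1\ge\sigma_2\ge\cdots$ be the eigenvalues, on $\mathcal E_{\lfloor T^2\rfloor}$, of the form with symbol $\tau/\sinh\pi\tau$ relative to the form with symbol $\tau\coth\pi\tau$. They lie in $(0,1)$, and we write $\sigma_j=1/\cosh(\epsilon_j/2)$.

In suitable coordinates, $\Phi$ is a product of kernels $\exp(-\frac12(x^2+y^2)+\sigma_jxy)$. By Mehler's formula, the normalized squared singular values of such a kernel are the weights of $\mathrm{Geo}(\epsilon_j)$. Moreover,
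\[
\pi\tau\coth\pi\tau=1+\sum_{l\ge1}\frac{2\tau^2}{\tau^2+l^2},\qquad\frac{\pi\tau}{\sinh\pi\tau}=\prod_{l\ge1}\Big(1+\frac{\tau^2}{l^2}\Big)^{-1}.
\]
As functions of $\tau^2$, the first is increasing and concave, and the second is decreasing and convex. A normalized $\phi\in\mathcal E_j$ has $\int\tau^2|\widehat\phi|^2\le(\pi j/T)^2$. Jensen's inequality and the min-max principle thus give $\sigma_j\ge1/\cosh(\pi^2j/T)$, that is, $\epsilon_j\le2\pi^2j/T$. So $\mathrm{Geo}(\epsilon_j)$ is majorized by $\mathrm{Geo}(2\pi^2j/T)$. Since products preserve majorization,
\begin{equation}\label{major}
d_m(\Phi)^2\ge\PP(J_*>m).
\end{equation}

\emph{Comparison with $\Psi$.} Decompose $\X_A\oplus\X_B$ into the fibres $z+E$, each of which is a product set. Let $\psi_z$ and $\Phi_z$ be the normalized restrictions to the fibre of $\Psi$ and of $\exp(-\frac12\langle q,\vv\Lambda q\rangle)$. A kernel of rank at most $m$ keeps this property on almost every fibre. Hence $d_m(\Psi)^2\ge\E\,d_m(\psi_z)^2$, where the fibre is distributed according to $\mu$.

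Let $(f_j)$ be a basis of $E$ which is orthonormal for $\vv\Lambda$. Apply \eqref{BL} to the function $\psi_z/\Phi_z$ under the Gaussian density $\Phi_z^2$. This gives
\[
\tfrac12\|\psi_z-\Phi_z\|^2\le1-\langle\psi_z,\Phi_z\rangle^2\le\frac12\sum_j\int\langle f_j,\partial u-\vv\Lambda q\rangle^2\,\psi_z^2 .
\]
We average over $z$ and use \eqref{vac}. By H\"older's inequality and \eqref{sample}, $\langle f_j,\Lambda^{1+2\delta}f_j\rangle\le C\varepsilon^{4\delta}$. Thus $\E\|\psi_z-\Phi_z\|^2\le CT^2\varepsilon^{4\delta}$.

By \eqref{sample} again, the quadratic forms defining $\Phi_z$ and $\Phi$ agree up to a factor $1+\O(\varepsilon)$. So $\Phi_z$ is within $\O(T^2\varepsilon)$ of a translate of $\Phi$, and translations do not change $d_m$. If $m_0$ is large, we obtain $d_m(\Psi)^2\ge d_m(\Phi)^2-T^{-2}$. We conclude by \eqref{major}.
\end{proof}

We have $\E J_*^{1/2}\le\sum_j(\varrho_j^*)^{1/2}\le\prod_{j\ge1}(1-e^{-\pi^2j/T})^{-n}\le e^{CT}$. Using Markov's inequality for $t\ge2CT$ and Proposition~\ref{prop:lower} for smaller $t$, we get
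\begin{equation}\label{onesided}
\int_0^\infty\big(\PP(\log J_*>t)-\PP(\log J>t)\big)_+\dd t\le C .
\end{equation}
By \eqref{riemann} and \eqref{wyner},
\begin{equation}\label{meanstar}
\E\log J_*=\frac n3\log L+\O(\log\log L).
\end{equation}
Since $\Ent_L\ge\E\log J\ge\E\log J_*-C$, this proves the lower bound in Theorem~\ref{thm:ent}.

\subsection{The upper bound}

For $x\in A$, let $d(x):=\min\{x,L+1-x\}$.

\subsubsection{Step 1: A reference norm}

For $f\in\X$, let $f^\sharp$ be its piecewise linear interpolation. Define $\K$ by $\|f\|_\K^2=\langle f,\K f\rangle:=\D(\vv^{1/2}f^\sharp)$. Its symbol is
\[
\K(k)=\Lambda(k)^4\sum_{l\in\Z}|k+2\pi l|^{-3}\,\vv=\Lambda(k)\vv+\O(|k|^3),
\]
and $\K\asymp\Lambda$. By \eqref{XP}, as operators on $\X^\circ$,
\begin{equation}\label{XPK}
X\le\tfrac12\K^{-1}+C\Lambda^{\delta-1},\qquad P\le\tfrac12\K+C\Lambda^{1+\delta}.
\end{equation}
On $\X_A\oplus\X_B$, $\|\cdot\|_\K$ is a Euclidean norm. Let $\theta_1\ge\theta_2\ge\dots\ge1$ be the eigenvalues, on $\X_A$, of the form $\|f\|_\K^2$ relative to the form $\dist_\K(f,\X_B)^2$.

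\begin{lem}\label{lem:angles}
One has $\theta_1\le C\log^2L$. Moreover, there is $T'\le2\log L+C$ such that $\theta_i\le\coth^2(\pi^2j/T')$ whenever $j\ge1$ and $i>n(j+2)$.
\end{lem}

\begin{proof}
Let $h=f+b$ with $f\in\X_A$ and $b\in\X_B$. Since $h_0=0$, \eqref{green} and the Cauchy--Schwarz inequality give $|h_x|^2\le C\log L\,\|h\|_\K^2$ on $A$. By \eqref{sob},
\[
\|f\|_\K^2\le C\|h\|_\K^2+C\sum_{x\in A}\frac{|h_x|^2}{d(x)}\le C\log^2L\,\|h\|_\K^2 .
\]
This is the first claim.

Map the disc conformally onto a rectangle $(0,T')\times(0,\pi)$, so that the arcs $[1,L-1]$ and $[L,N]$ become the bottom and the top. Then $T'/\pi$ is the least Dirichlet integral of a function equal to $0$ on the first arc and to $1$ on the second. By \eqref{coord}, in the strip both arcs lie in $|s|\le s_0:=\log L+C$. Consider the trial function $(s,y)\mapsto\frac12+\chi(s)(y/\pi-\frac12)$, where the cutoff $\chi$ equals $1$ for $|s|\le s_0$ and $0$ for $|s|\ge s_0+1$. It gives $T'\le2\log L+C$.

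Now impose the $3n$ conditions $f_1=f_{L-1}=f_L=0$. Then $f^\sharp$ is supported on the bottom and $b^\sharp$ on the top. Let $c_l\in\R^n$ be the orthonormal sine coefficients of $\vv^{1/2}f^\sharp$ on the bottom, and $\tau_l=\pi l/T'$. Separating variables, with zero values and then with free values on the top, we find
\[
\|f\|_\K^2=\sum_{l\ge1}\tau_l\coth(\pi\tau_l)|c_l|^2,\qquad\|f+b\|_\K^2\ge\sum_{l\ge1}\tau_l\tanh(\pi\tau_l)|c_l|^2 .
\]
Under the $n(j-1)$ further conditions $c_1=\dots=c_{j-1}=0$, the ratio is at most $\coth^2(\pi\tau_j)$. The min-max principle concludes the proof.
\end{proof}

\subsubsection{Step 2: Slow and fast variables}

Let $\eta:=(\log L)^{-3}$. We partition $A$ into intervals $I$, called cells, and write $d_I=\min_Id$.
\begin{itemize}[leftmargin=*]
\item The set $\{d<Y\}$ is divided dyadically into $\O(\log Y)$ \emph{outer cells}, with $|I|\le d_I$.
\item The rest is divided into $\O(\eta^{-1}\log L)$ \emph{inner cells}, with $\eta d_I/4\le|I|\le\eta d_I$.
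\end{itemize}
Let $G\subset\X_A$ be the space of functions which are constant on each cell. Let $F\subset\X_A$ be the space of functions with sum zero on each cell. Note that $\dim G=\O(\log^4L)$.

For $g\in G$, let $h_g\in\X_A\oplus\X_B$ represent the functional $\langle g,\cdot\rangle$ in the scalar product of $\K$, and let $f_g:=\mathbf 1_Ah_g$. Then $h_g$ is $\K$-orthogonal to $\X_B$, and therefore
\begin{equation}\label{dual}
\langle g',f_g\rangle=\langle h_{g'},\K h_g\rangle,\qquad\|h_g\|_\K=\dist_\K(f_g,\X_B).
\end{equation}
Choose a basis $(g_j)$ of $G$ which is orthonormal for the norm $g\mapsto\|h_g\|_\K$. By \eqref{dual}, the restriction $q_A$ of $q$ to $A$ decomposes as
\[
q_A=\sum_jQ_jf_{g_j}+y,\qquad Q_j:=\langle g_j,q\rangle,\quad y\in F.
\]
We call $Q$ the slow variables and $y$ the fast ones. The momentum conjugate to $Q_j$ is $\langle f_{g_j},p\rangle$.

Let $\Ent_{\rm slow}$ be the entropy of the reduced state of the slow variables. Let $\Ent_{\rm fast}$ be the $\mu$-average over $Q$ of the entanglement entropy, between $y$ and $q_B$, of the normalized slice $\Psi(Q,\cdot,\cdot)$. Lemma~\ref{lem:measure} gives
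\begin{equation}\label{split}
\Ent_L\le\Ent_{\rm slow}+\Ent_{\rm fast}.
\end{equation}

\subsubsection{Step 3: The slow variables}

\begin{prop}\label{prop:slow}
$\Ent_{\rm slow}\le\frac n3\log L+C(\log\log L)^2$.
\end{prop}

\begin{proof}
The covariance matrices $X_G$ and $P_G$ of the slow positions and momenta represent, in the basis $(g_j)$, the forms $\var\langle g,q\rangle$ and $\var\langle f_g,p\rangle$ on $G$. Let $g^\circ\in\X^\circ$ be obtained from $g$ by assigning the value $-\sum_xg(x)$ to the site $0$. Then $\var\langle g,q\rangle=\langle g^\circ,Xg^\circ\rangle$, and $h_g$ equals $\K^{-1}g^\circ$ up to a constant. Hence \eqref{XPK} gives
\begin{equation}\label{crude}
\var\langle g,q\rangle\le C\|h_g\|_\K^2,\qquad\var\langle f_g,p\rangle\le C\|f_g\|_\K^2 .
\end{equation}

We improve these bounds on the subspace $G_0$ of those $g$ which vanish on the outer cells, have sum zero, and satisfy $h_g(L+1)=0$. Its codimension is $m=\O(\log\log L)$.

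For $g\in G_0$, let $\phi$ be the product of $g$ with a tent of height one on each inner cell. Then $\langle g,\phi\rangle\ge c|g|^2$ and $\|\phi\|_{1/2}^2\le|\phi||\nabla\phi|\le C|g|^2/(\eta Y)$. By duality, $|g|^2\le C\|h_g\|_\K^2/(\eta Y)$. As $h_g$ vanishes at $0$ and at $L+1$, we also have
\[
|\nabla f_g|^2\le|\nabla h_g|^2\le C|g|^2\le C\|f_g\|_\K^2/(\eta Y).
\]
H\"older's inequality now controls the error terms in \eqref{XPK}. With $\varepsilon:=C(\eta Y)^{-\delta}$, we obtain
\[
\var\langle g,q\rangle\le\frac{1+\varepsilon}2\|h_g\|_\K^2,\qquad\var\langle f_g,p\rangle\le\frac{1+\varepsilon}2\|f_g\|_\K^2,\qquad g\in G_0 .
\]

By \eqref{dual} and the min-max principle, the $(m+1)$-th largest eigenvalue of $X_G$ is at most $(1+\varepsilon)/2$, and the $(m+i)$-th largest eigenvalue of $P_G$ is at most $(1+\varepsilon)\theta_i/2$. Let $\nu_1\ge\nu_2\ge\cdots$ be the singular values of $X_G^{1/2}P_G^{1/2}$. Weyl's inequality for products, \eqref{crude} and Lemma~\ref{lem:angles} give
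\[
\nu_{2m+i}\le\tfrac12(1+\varepsilon)\theta_i^{1/2},\qquad\nu_1\le C\log L .
\]
Using Lemmas~\ref{lem:gauss} and~\ref{lem:angles} and the subadditivity of $\mathrm g$, we conclude that
\[
\Ent_{\rm slow}\le\sum_i\mathrm g(\nu_i-\tfrac12)\le(2m+3n)\,\mathrm g(C\log L)+n\sum_{j\ge1}\mathrm h(2\pi^2j/T')+\dim G\cdot\mathrm g(C\varepsilon\log L).
\]
The first term is $\O((\log\log L)^2)$. The second is at most $\frac n3\log L+C$ by \eqref{riemann}. The third is $\O(1)$ if $m_0$ is large.
\end{proof}

\subsubsection{Step 4: The fast variables}

\begin{prop}\label{prop:fast}
$\Ent_{\rm fast}\le C(\log\log L)^2$.
\end{prop}

\begin{proof}
Fix $x\in A$. Every $b\in\X_B$ vanishes at distance less than $d(x)$ from $x$. So \eqref{sob} gives
\[
\|b\|_{1/2}^2\ge c\,d(x)\sum_{z\in B}\frac{|b_z|^2}{|z-x|^2}.
\]
Apply \eqref{BL} to the conditional law of $q_B$ given $q_A$, and then Proposition~\ref{prop:decay} on dyadic shells. Summing over the $n$ components of $\partial_xu=\partial u/\partial q_x$, we get
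\begin{equation}\label{fisher}
\E\var(\partial_xu\,|\,q_A)\le\frac C{d(x)}\sum_{|z|\ge d(x)}|z|^2\,\E|M_{z0}|^2\le C\,\frac{\log(2d(x))}{d(x)^2}.
\end{equation}

Let $\Lambda_I$ be the square root of the Neumann Laplacian of the cell $I$, extended by zero to $\X$. The square root is operator monotone, so $\Lambda\ge\sum_I\Lambda_I$. Now fix $Q$, and let $e^{-W(y)}$ be the conditional density of $y$. Lemma~\ref{lem:convex} and Pr\'ekopa's theorem on marginals of log-concave functions give $W''\ge c\sum_I\Lambda_I$ on $F$.

The space $F$ has an orthonormal basis of eigenvectors of $\sum_I\Lambda_I$, each supported in one cell. For the cell $I$ the eigenvalues are $2\sin(\pi l/(2|I|))\asymp l/|I|$, where $1\le l<|I|$, each with multiplicity $n$. We rescale the corresponding coordinates so that $W''\ge\mathrm{Id}$, and apply Lemma~\ref{lem:fisher} with the weights $\beta_Il$, for some $\beta_I\ge1$. The factor $l$ in the weight cancels the factor $1/l$ which comes from the rescaling. Averaging over $Q$, and using Bessel's inequality and \eqref{fisher}, we obtain
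\begin{align*}
\Ent_{\rm fast}&\le\sum_I\Big(C\beta_I|I|\sum_{x\in I}\E\var(\partial_xu\,|\,q_A)-n\sum_{l\ge1}\log(1-e^{-\beta_Il})\Big)\\
&\le C\sum_I\Big(\beta_I\frac{|I|^2}{d_I^2}\log(2d_I)+e^{-\beta_I}\Big).
\end{align*}
On the outer cells take $\beta_I=1$. They contribute $\O(\log^2Y)$. On the inner cells take $\beta_I=4\log\log L$. They contribute at most
\[
C\eta^{-1}\log L\,\big(\eta^2\log L\log\log L+\log^{-4}L\big)=\O(1).\qedhere
\]
\end{proof}

Inequality \eqref{split} and Propositions~\ref{prop:slow} and~\ref{prop:fast} complete the proof of Theorem~\ref{thm:ent}.

\begin{rem}\label{rem:cm}
Multiply $\Psi$ by a fixed Gaussian function of $N^{-1}\sum_xq_x$, to obtain a state on $\bigotimes_xL^2(\R^n)$. Let $\Ent_L'$ be the entropy of the sites of $A$ in this state. In both settings the block factorizes into its internal degrees of freedom and its centre of mass, the latter being measured from $q_0$ or from the origin. The internal state is the same in both settings. By \eqref{XP}, the centre of mass and the total momentum of the block have variances $\O(\log N)$. Lemma~\ref{lem:gauss}, subadditivity and the Araki--Lieb inequality then give $|\Ent_L'-\Ent_L|\le C\log\log N$.
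\end{rem}

\subsection{Central limit theorem; Proof of Theorem~\ref{thm:clt}}

The $L^1$-Wasserstein distance between the laws of $\log J$ and $\log J_*$ equals $\E\log J-\E\log J_*$ plus twice the integral in \eqref{onesided}. By the upper bound of Theorem~\ref{thm:ent} and \eqref{meanstar}, it is $\O((\log\log L)^2)$. By \eqref{wyner}, the non-negative variables $-\log\varrho_J-\log J$ and $-\log\varrho^*_{J_*}-\log J_*$ have means $\O(\log\log L)$. All these errors are $o(\sqrt{\log L})$, so it suffices to prove the limit theorem for $-\log\varrho^*_{J_*}$.

Up to a constant, this variable is a sum of independent terms $\epsilon Z$, where $Z$ has law $\mathrm{Geo}(\epsilon)$ and $\epsilon$ runs $n$ times through the values $2\pi^2j/T$, $1\le j\le T^2$. Its mean is $nT/6+\O(\log T)$ by \eqref{riemann}. Its variance is
\[
\sum_\epsilon\frac{\epsilon^2}{4\sinh^2(\epsilon/2)}=\frac{nT}{2\pi^2}\int_0^\infty\frac{\epsilon^2\,\dd\epsilon}{4\sinh^2(\epsilon/2)}+\O(1)=\frac{nT}6+\O(1).
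\]
The third absolute central moments are $\O(e^{-\epsilon/2})$, so their sum is $\O(T)$. Since $T=2\log L+\O(\log\log L)$, Lyapunov's theorem gives the result. \qed

\appendix

\section{Entropy inequalities}\label{sec:app}

We write $\Ent(\rho)=-\tr\rho\log\rho$. For a unit vector $\psi$ in a product of two spaces, $\Ent(\psi)$ is the common entropy of its two reduced states. The first two lemmas are standard.

\begin{lem}\label{lem:measure}
Let $\Psi(Q,y,b)$ be a unit vector in $L^2$. Let $\pi(\dd Q)$ be the marginal of $|\Psi|^2$, $\psi_Q$ the normalized slice, and $\rho_1$ the reduced state of the variable $Q$. Then the reduced state $\rho_3$ of the variable $b$ satisfies
\[
\Ent(\rho_3)\le\Ent(\rho_1)+\int\Ent(\psi_Q)\,\pi(\dd Q).
\]
\end{lem}

\begin{proof}
Let $\sigma_Q=\tr_y|\psi_Q\rangle\langle\psi_Q|$ and $\rho_{23}=\int|\psi_Q\rangle\langle\psi_Q|\,\pi(\dd Q)$. Relative entropy decreases under a partial trace \cite{Li}, so
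\[
-\tr(\sigma_Q\log\rho_3)\le\Ent(\sigma_Q)-\langle\psi_Q,(\log\rho_{23})\psi_Q\rangle ,
\]
all three terms being in $[0,\infty]$. Integrate against $\pi$, and use $\Ent(\rho_{23})=\Ent(\rho_1)$.
\end{proof}

If $\mathcal N_j$ are the number operators of finitely many oscillators and $\beta_j>0$, the Gibbs variational principle gives
\begin{equation}\label{gibbs}
\Ent(\rho)\le\sum_j\big(\beta_j\tr(\rho\mathcal N_j)-\log(1-e^{-\beta_j})\big).
\end{equation}

\begin{lem}\label{lem:gauss}
Let $\rho$ be a state on $L^2(\R^m)$ whose positions and momenta have covariance matrices $X$ and $P$. If $\nu_j$ are the singular values of $X^{1/2}P^{1/2}$, then $\Ent(\rho)\le\sum_j\mathrm g(\nu_j-\frac12)$.
\end{lem}

\begin{proof}
After a translation in phase space and a linear change of variables, the means vanish and $X=P=\mathrm{diag}(\nu_j)$. Then $\tr(\rho\mathcal N_j)=\nu_j-\frac12$. Optimize \eqref{gibbs} over the $\beta_j$.
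\end{proof}

The last inequality applies to states which are far from Gaussian. It uses the anisotropic form of Caffarelli's contraction theorem \cite{Ca}, proved in \cite{Va,CP}:
\begin{quote}
If $e^{-W}$ is a probability density on $\R^m$ with $W''\ge\mathsf B^2$, where $\mathsf B$ is a constant positive definite matrix, then the Brenier map $\mathcal T_0$ from the standard Gaussian measure to $e^{-W}$ is Lipschitz, and its symmetric Jacobian satisfies $0\le\mathcal T_0'\le\mathsf B^{-1}$ almost everywhere.
\end{quote}
Contractions of this kind were used to compare spectra by E.~Milman \cite{Mi}.

\begin{lem}\label{lem:fisher}
Let $\psi=e^{-u}$ be a unit vector in $L^2(\R^m_y\times\R^{m'}_b)$, where $u$ is smooth and $u''$ is bounded above and below by positive constants. Suppose that the $y$-marginal $e^{-W}$ of $\psi^2$ satisfies $W''\ge\mathrm{Id}$. Then for all $\beta_1,\dots,\beta_m>0$, with expectations taken under $\psi^2$,
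\[
\Ent(\psi)\le\sum_{j=1}^m\Big(\beta_j\,\E\var(\partial_{y_j}u\,|\,y)-\log(1-e^{-\beta_j})\Big).
\]
\end{lem}

\begin{proof}
The unit vectors $\phi_y:=e^{W(y)/2}\psi(y,\cdot)$ of $L^2(\dd b)$ depend on $y$ in a $C^1$ way, and
\[
\partial_{y_j}\phi_y=-\big(\partial_{y_j}u-\E[\partial_{y_j}u\,|\,y]\big)\phi_y,\qquad\|\partial_{y_j}\phi_y\|^2=\var(\partial_{y_j}u\,|\,y).
\]
The reduced state of $b$ is $\int|\phi_y\rangle\langle\phi_y|e^{-W(y)}\dd y$.

Let $\mathsf B=\mathrm{diag}(\beta_j)$. Apply the contraction theorem to the law of $\mathsf B^{-1}y$, and put $\mathcal T=\mathsf B\mathcal T_0$. This map sends the standard Gaussian measure $\gamma$ to $e^{-W}$, and
\[
\|\mathsf B^{-1/2}\mathcal T'\mathsf B^{1/2}\|=\|\mathsf B^{1/2}\mathcal T_0'\mathsf B^{1/2}\|\le1 .
\]
The vector $\widetilde\psi(\xi,b):=\phi_{\mathcal T(\xi)}(b)$ of $L^2(\gamma)\otimes L^2(\dd b)$ has the same reduced state in $b$ as $\psi$, so $\Ent(\widetilde\psi)=\Ent(\psi)$. On $L^2(\gamma)$ the number operators are $\mathcal N_j=\partial_{\xi_j}^*\partial_{\xi_j}$. By the chain rule and the last bound,
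\[
\sum_j\beta_j\|\partial_{\xi_j}\widetilde\psi\|^2=\int\big\|(\partial_y\phi)_{\mathcal T(\xi)}\,\mathcal T'(\xi)\mathsf B^{1/2}\big\|_{\rm HS}^2\,\gamma(\dd\xi)\le\sum_j\beta_j\,\E\|\partial_{y_j}\phi_y\|^2 .
\]
It remains to apply \eqref{gibbs} to the reduced state of $\xi$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AW} S.~Armstrong and W.~Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. \emph{Comm. Pure Appl. Math.} 75, 2022.
\bibitem{AEPW} K.~Audenaert, J.~Eisert, M.~B. Plenio and R.~F. Werner. Entanglement properties of the harmonic chain. \emph{Phys. Rev. A} 66, 042327, 2002.
\bibitem{BeL} J.~Bergh and J.~L\"ofstr\"om. \emph{Interpolation Spaces}. Springer, 1976.
\bibitem{Bi} J.-M. Bismut. Linear quadratic optimal stochastic control with random coefficients. \emph{SIAM J. Control Optim.} 14, 1976.
\bibitem{BR} A.~Botero and B.~Reznik. Spatial structures and localization of vacuum entanglement in the linear harmonic chain. \emph{Phys. Rev. A} 70, 052329, 2004.
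\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22, 1976.
\bibitem{BCMNS} S.~Bravyi, L.~Caha, R.~Movassagh, D.~Nagaj and P.~W. Shor. Criticality without frustration for quantum spin-1 chains. \emph{Phys. Rev. Lett.} 109, 207202, 2012.
\bibitem{Ca} L.~A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.
\bibitem{CC} P.~Calabrese and J.~Cardy. Entanglement entropy and quantum field theory. \emph{J. Stat. Mech.}, P06002, 2004.
\bibitem{CL} P.~Calabrese and A.~Lefevre. Entanglement spectrum in one-dimensional systems. \emph{Phys. Rev. A} 78, 032329, 2008.
\bibitem{CP} S.~Chewi and A.-A. Pooladian. An entropic generalization of Caffarelli's contraction theorem via covariance inequalities. \emph{C. R. Math.} 361, 2023.
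\bibitem{CS} J.~G. Conlon and T.~Spencer. A strong central limit theorem for a class of random surfaces. \emph{Comm. Math. Phys.} 325, 2014.
\bibitem{DL} A.~Deleporte and G.~Lambert. Widom's conjecture: variance asymptotics and entropy bounds for counting statistics of free fermions. arXiv:2405.07796, 2024.
\bibitem{DD} T.~Delmotte and J.-D. Deuschel. On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model. \emph{Probab. Theory Related Fields} 133, 2005.
\bibitem{ECP} J.~Eisert, M.~Cramer and M.~B. Plenio. Area laws for the entanglement entropy. \emph{Rev. Mod. Phys.} 82, 2010.
\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} 29, 2001.
\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.
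\bibitem{Ha} M.~B. Hastings. An area law for one-dimensional quantum systems. \emph{J. Stat. Mech.}, P08024, 2007.
\bibitem{HRMD} C.~M. Herdman, P.-N. Roy, R.~G. Melko and A.~Del Maestro. Spatial entanglement entropy in the ground state of the Lieb--Liniger model. arXiv:1606.03396, 2016.
\bibitem{HLW} C.~Holzhey, F.~Larsen and F.~Wilczek. Geometric and renormalized entropy in conformal field theory. \emph{Nucl. Phys. B} 424, 1994.
\bibitem{JK} B.-Q. Jin and V.~E. Korepin. Quantum spin chain, Toeplitz determinants and the Fisher--Hartwig conjecture. \emph{J. Stat. Phys.} 116, 2004.
\bibitem{KM} J.~P. Keating and F.~Mezzadri. Random matrix theory and entanglement in quantum spin chains. \emph{Comm. Math. Phys.} 252, 2004.
\bibitem{Ko} V.~E. Korepin. Universality of entropy scaling in one dimensional gapless models. \emph{Phys. Rev. Lett.} 92, 096402, 2004.
\bibitem{LSS} H.~Leschke, A.~V. Sobolev and W.~Spitzer. Scaling of R\'enyi entanglement entropies of the free Fermi-gas ground state: a rigorous proof. \emph{Phys. Rev. Lett.} 112, 160403, 2014.
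\bibitem{Li} G.~Lindblad. Completely positive maps and entropy inequalities. \emph{Comm. Math. Phys.} 40, 1975.
\bibitem{MZ} P.~Ma and D.~Zheng. Widom asymptotics for spatial compressions of Schr\"odinger spectral projections. arXiv:2610.29076, 2026.
\bibitem{Me} N.~G. Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa} 17, 1963.
\bibitem{Mi} E.~Milman. Spectral estimates, contractions and hypercontractivity. \emph{J. Spectr. Theory} 8, 2018.
\bibitem{MT} F.~Murat and L.~Tartar. $H$-convergence. In \emph{Topics in the Mathematical Modelling of Composite Materials}. Birkh\"auser, 1997.
\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.
\bibitem{NF} Y.~O. Nakagawa and S.~Furukawa. Capacity of entanglement and distribution of density matrix eigenvalues in gapless systems. arXiv:1708.08924, 2017.
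\bibitem{SRL} H.~F. Song, S.~Rachel and K.~Le Hur. General relation between entanglement and fluctuations in one dimension. \emph{Phys. Rev. B} 82, 012405, 2010.
\bibitem{Va} S.~I. Valdimarsson. On the Hessian of the optimal transport potential. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 6, 2007.
\bibitem{VLRK} G.~Vidal, J.~I. Latorre, E.~Rico and A.~Kitaev. Entanglement in quantum critical phenomena. \emph{Phys. Rev. Lett.} 90, 227902, 2003.
\bibitem{Wy} A.~D. Wyner. An upper bound on the entropy series. \emph{Information and Control} 20, 1972.
\end{thebibliography}

\end{document}
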